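\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}
\title{Curvature of four dimensional shrinking Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the curvature tensor of every complete four dimensional shrinking gradient Ricci soliton satisfies $|\Rm|\leq C\,S,$ where $S$ is the scalar curvature. Munteanu and Wang proved this when $S$ is bounded; here no curvature assumption is made. In particular, the curvature of such a soliton grows at most quadratically. Corresponding estimates hold for all covariant derivatives. The main step is a lower bound for the pointed Nash entropy at small scales. The same argument shows that an orientable soliton has bounded curvature unless $\Sp^2\times\RR^2$ occurs as one of its limits at infinity.
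\end{abstract}

\maketitle

The subject of this paper is the curvature at infinity of shrinking gradient Ricci solitons. These are the complete connected manifolds $(M,g)$ carrying a function $f$ with
\begin{equation*}
\Ric+\Hess(f)=\frac12\,g.
\end{equation*}
They generate self-similar Ricci flows and serve as models for finite time singularities. In dimension three they have been classified through the work of Perelman \cite{P}, Naber \cite{N}, Ni and Wallach \cite{NW}, and Cao, Chen and Zhu \cite{CCZ}. All of them have nonnegative curvature operator, so that the scalar curvature $S$ dominates the curvature tensor $\Rm.$

In dimension four the curvature operator need not have a sign. Nevertheless, Munteanu and Wang \cite{MW1} proved that $|\Rm|\leq C\,S$ and $|\nabla\Rm|\leq C\,S,$ provided that $S$ is bounded. The study of the ends of such solitons in \cite{MW2, LZ} is carried out under the same hypothesis. It holds for K\"ahler surfaces by Li and Wang \cite{LW3}, but it is not known in general.

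Two partial results allow $S$ to be unbounded. Cao, Ribeiro and Zhou \cite{CRZ} obtained polynomial bounds for the curvature when $S\leq A+\varepsilon f$ with $\varepsilon$ small. Chow, Freedman, Shin and Zhang \cite{CFSZ} showed that the curvature grows at most quadratically if the soliton is a blow-up limit of a compact Ricci flow. We refer to \cite{Ca} for a survey. Our main result removes the hypothesis altogether.

\begin{theorem}
\label{Main}
Let $(M,g,f)$ be a four dimensional shrinking gradient Ricci soliton. Then there is a constant $C>0$ such that
\begin{equation*}
|\Rm|\leq C\,S\quad\text{on }M.
\end{equation*}
More generally, for each $k\geq0$ there is a constant $C_k>0$ such that
\begin{equation*}
|\nabla^k\Rm|\leq C_k\,S\,(1+S)^{\frac k2}\quad\text{on }M.
\end{equation*}
\end{theorem}

For bounded $S,$ the cases $k=0,1$ are the estimates of \cite{MW1}. The scalar curvature of a shrinking soliton grows at most quadratically in the distance $r$ to a fixed point. Hence Theorem \ref{Main} gives
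\begin{equation*}
|\nabla^k\Rm|\leq C_k\,(1+r)^{2+k}
\end{equation*}
on every four dimensional shrinking soliton, which extends the bound of \cite{CFSZ} beyond singularity models. The constants depend on the soliton. They are obtained by a compactness argument and, unlike those of \cite{MW1}, are not explicit.

The method of \cite{MW1} works on the level sets of $f$ and requires $|\nabla f|$ to be large at infinity. Without a bound on $S,$ the critical points of $f$ may go to infinity. One must then exclude a divergent sequence of Ricci flat bubbles, on which $|\Rm|$ is far larger than $S.$ In \cite{CFSZ} this is done using the topology of the compact manifold from which the soliton arises. We use instead the pointed Nash entropy $\NN_x(\tau)$ at the point $x$ and the scale $\sqrt\tau,$ whose definition is recalled in Section \ref{Heat}.

\begin{theorem}
\label{Entropy}
Let $(M,g,f)$ be an orientable four dimensional shrinking gradient Ricci soliton. Then
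\begin{equation*}
\lim_{\tau\to0}\ \inf_{x\in M}\NN_x(\tau)\geq\ln\frac2e.
\end{equation*}
\end{theorem}

The number $\ln\frac2e$ is the entropy of the cylinder $\Sp^2\times\RR^2.$ What matters is that it exceeds $-\ln2,$ the largest entropy of a nontrivial flat cone $\RR^4/\Gamma.$ The threshold $-\ln 2$ also appears in the five dimensional curvature estimate of Li, Ou, Qu and Wu \cite{LOQW}, where a global entropy bound and a bound on $S$ are both assumed. In Theorem \ref{Entropy} the entropy of the soliton itself is arbitrary.

The proof of Theorem \ref{Entropy} is a dimension reduction argument in the spirit of Federer. Using self-similarity, we move a hypothetical sequence of points of low entropy onto one hypersurface in the space-time of the Ricci flow. There they accumulate at the singular time. Blowing up at a scale determined by two of them produces a soliton $N^3\times\RR$ with two points of low entropy that are far apart in the factor $N.$ The three dimensional classification does not allow this. The argument rests on Bamler's theory \cite{B1, B2, B3}, which Li and Wang \cite{LW1, LW2} extended to shrinking solitons without curvature assumptions. The closest earlier use of that theory is by Bertellotti and Buzano \cite{BB}. They proved that limits along an integral curve of $\nabla f$ going to infinity split a line if $S$ is bounded along the curve.

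We do not prove that $S$ is bounded. The argument does, however, identify the only way in which this can fail.

\begin{theorem}
\label{Sheet}
Let $(M,g,f)$ be an orientable four dimensional shrinking gradient Ricci soliton with unbounded curvature. Then there are points $q_i\to\infty$ such that $(M,g,q_i)$ converges smoothly to $\Sp^2\times\RR^2.$
\end{theorem}

The scalar curvature of $\Sp^2\times\RR^2$ equals one. So a four dimensional shrinking soliton, orientable or not, has bounded curvature whenever $S$ stays away from $1$ outside a compact set.

\section{Heat kernel and entropy}
\label{Heat}

In this section, we fix the notation and state the results from the literature that are needed. Let $(M,g,f)$ be a four dimensional shrinking gradient Ricci soliton. We normalize $f$ by
\begin{equation}
S+|\nabla f|^2=f, \label{norm}
\end{equation}
so that $\Delta_f f=2-f$ for $\Delta_f=\Delta-\langle\nabla f,\nabla\rangle.$ By Chen \cite{Ch} and the strong maximum principle, $S>0$ unless $M$ is flat $\RR^4.$ By Cao and Zhou \cite{CZ},
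\begin{equation}
\frac14\,(r-c)_+^2\leq f\leq\frac14\,(r+c)^2. \label{growth}
\end{equation}
In particular, $f$ is proper. The entropy of the soliton is
\begin{equation*}
\mu=\ln\int_M(4\pi)^{-2}e^{-f}dv.
\end{equation*}
It equals $0$ for $\RR^4.$ For $\Sp^2\times\RR^2,$ where the sphere has area $8\pi$ and $f=1+\frac14|x|^2,$ it equals $\ln\frac2e.$

Let $\Phi_\sigma$ be the flow of $\nabla f.$ For $t<0$ put
\begin{equation*}
\phi_t=\Phi_{-\ln|t|},\qquad g(t)=|t|\,\phi_t^*g,\qquad F(x,t)=|t|\,f(\phi_t(x)).
\end{equation*}
Then $g(t)$ is a Ricci flow with $g(-1)=g.$ We denote its distance by $d_t$ and write $\square=\partial_t-\Delta_{g(t)}.$ With respect to $g(t),$
\begin{equation}
\square F=-2,\qquad|\nabla F|^2=F-t^2S,\qquad\Hess(F)=\frac12\,g(t)-|t|\,\Ric. \label{F}
\end{equation}
It follows that $\sqrt{F(\cdot,t)}$ is $\frac12$-Lipschitz for $d_t.$

Let $K(x,t;y,s)$ be the heat kernel of this flow, constructed in \cite{LW1}. It is the increasing limit of the Dirichlet heat kernels of an exhaustion of $M,$ and
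\begin{equation*}
d\nu_{x,t;s}=K(x,t;\cdot,s)\,dv_{g(s)}
\end{equation*}
is a probability measure for $s<t.$ We set $\nu_{x,t;t}=\delta_x.$ The pointed Nash entropy is
\begin{equation*}
\NN_{(x,t)}(\tau)=-\int_M\ln K(x,t;\cdot,t-\tau)\,d\nu_{x,t;t-\tau}-2\ln(4\pi\tau)-2,
\end{equation*}
and we abbreviate $\NN_x=\NN_{(x,-1)}.$ This quantity is invariant under parabolic rescaling. Since $\Phi_{\ln\lambda}^*\,g(\lambda t)=\lambda\,g(t)$ for $\lambda>0,$ we have
\begin{equation}
\NN_{(x,t)}(\tau|t|)=\NN_{\phi_t(x)}(\tau). \label{scale}
\end{equation}

The following facts are due to Li and Wang. Part (a) is \cite[Theorem 15]{LW1}, parts (b) and (c) are in \cite[Section 3]{LW2}, and parts (d) and (e) are \cite[Theorems 1.1 and 1.5]{LW2}. For compact flows, (b)--(e) go back to Bamler \cite{B1}.

\begin{theorem}
\label{LW}
There are universal constants $H,\varepsilon_0>0$ such that the following hold on every four dimensional shrinking gradient Ricci soliton.
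\begin{enumerate}
\item[(a)] $K(x,t;y,s)\leq e^{-\mu}\,(4\pi(t-s))^{-2}.$
\item[(b)] For $s\leq t$ there is a point $z\in M,$ called a center of $(x,t)$ at time $s,$ with
\begin{equation*}
\int_M d_s^2(z,\cdot)\,d\nu_{x,t;s}\leq H\,(t-s).
\end{equation*}
\item[(c)] $\NN_{(x,t)}(\tau)$ is nonincreasing in $\tau$ and takes values in $[\mu,0].$
\item[(d)] For fixed $s_0,$ the function $v(x,t)=\NN_{(x,t)}(t-s_0)$ is smooth for $t>s_0$ and satisfies $|\nabla v|^2\leq\frac2{t-s_0}$ and $\square v\geq-\frac2{t-s_0}.$
\item[(e)] If $\NN_{(x,t)}(\rho^2)\geq-\varepsilon_0,$ then $|\Rm|\leq(\varepsilon_0\rho)^{-2}$ on $B_{g(t)}(x,\varepsilon_0\rho)\times[t-(\varepsilon_0\rho)^2,t].$
\end{enumerate}
\end{theorem}

We also need the compactness theorem for sequences with asymptotically constant entropy. Bamler proved it for compact flows \cite[Theorems 2.5, 2.18 and 2.46]{B3}. His theory is carried over to rescalings of the flows of shrinking solitons, with no curvature assumption, in \cite[Section 6]{LW2}; see in particular Theorems 6.10 and 6.12 there, and also \cite{BB}. We state only the part that is used.

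\begin{theorem}
\label{Compact}
Let $(M,g,f)$ be a four dimensional shrinking gradient Ricci soliton. Let $x_i\in M,$ $t_i<0$ and $\lambda_i>0$ satisfy
\begin{equation*}
\lim_{i\to\infty}\NN_{(x_i,t_i)}(\lambda_i\tau)=W\quad\text{for every }\tau>0.
\end{equation*}
Then a subsequence of the flows $g_i(t)=\lambda_i^{-1}g(t_i+\lambda_it),$ $t<0,$ converges to the self-similar flow of a complete connected shrinking gradient Ricci soliton orbifold $(X,h,f_X)$ with isolated singularities and entropy $W.$ The convergence is smooth on compact subsets of $X_{\mathrm{reg}}\times(-\infty,0),$ where $X_{\mathrm{reg}}$ is the complement of the singular points. On these sets, the rescaled conjugate heat kernels based at $(x_i,t_i)$ converge smoothly to a positive function.
\end{theorem}

We now draw two consequences of Theorem \ref{LW}. The first locates the centers of a point and bounds their entropy.

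\begin{lemma}
\label{Center}
Let $s\leq t<0$ and let $z$ be a center of $(x,t)$ at time $s.$
\begin{enumerate}
\item[(i)] If $v$ is smooth and bounded below on $M\times[s,t]$ and $\square v\geq0,$ then $\int_Mv(\cdot,s)\,d\nu_{x,t;s}\leq v(x,t).$
\item[(ii)] We have $\int_MF(\cdot,s)\,d\nu_{x,t;s}=F(x,t)+2(t-s).$ If $F(x,t)=1,$ then
\begin{equation}
\left|\sqrt{F(z,s)}-1\right|\leq|s|+\frac12\sqrt{H|s|}. \label{radial}
\end{equation}
\item[(iii)] For every $T>0,$
\begin{equation*}
\NN_{(z,s)}(T|s|)\leq\NN_{(x,t)}(t-s+T|s|)+\eta(T),
\end{equation*}
where $\eta(T)=2\ln\left(1+\frac1T\right)+\sqrt{\frac{2H}T}.$
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we may add a constant and assume $v\geq0.$ The maximum principle gives the inequality for the Dirichlet kernel of each domain of the exhaustion, and we pass to the limit.

For (ii), fix a smooth concave nondecreasing function $\chi$ with $\chi(a)=a$ for $a\leq1$ and $\chi$ constant for $a\geq2.$ By (\ref{growth}), the function $v_R=R\,\chi(F/R)$ is constant outside a compact subset of $M\times[s,t].$ Therefore,
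\begin{equation*}
v_R(x,t)=\int_Mv_R\,d\nu_{x,t;s}+\int_s^t\int_M\square v_R\,d\nu_{x,t;s'}\,ds'.
\end{equation*}
By (\ref{F}),
\begin{equation*}
\square v_R=-2\chi'(F/R)-R^{-1}\chi''(F/R)\,|\nabla F|^2
\end{equation*}
is bounded independently of $R$ and tends to $-2$ pointwise as $R\to\infty.$ As $v_R$ increases to $F,$ the identity follows. Since $\sqrt F$ is $\frac12$-Lipschitz, the triangle inequality in $L^2(\nu_{x,t;s})$ now gives
\begin{equation*}
\left|\sqrt{F(z,s)}-\sqrt{F(x,t)+2(t-s)}\right|\leq\frac12\sqrt{H(t-s)}.
\end{equation*}
This implies (\ref{radial}), because $t-s\leq|s|.$

For (iii), let $s_0=s-T|s|.$ By Theorem \ref{LW}(c) and (d), part (i) applies to the function $\NN_{(y,t')}(t'-s_0)+2\ln(t'-s_0)$ of $(y,t').$ Together with the gradient bound in (d), it yields
\begin{align*}
\NN_{(x,t)}(t-s_0)+2\ln\frac{t-s_0}{T|s|}&\geq\int_M\NN_{(y,s)}(T|s|)\,d\nu_{x,t;s}(y)\\
&\geq\NN_{(z,s)}(T|s|)-\sqrt{\frac2{T|s|}}\,\sqrt{H(t-s)}.
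\end{align*}
Using $t-s\leq|s|$ once more, we obtain (iii).
\end{proof}

The second consequence is the lower semicontinuity of the entropy.

\begin{lemma}
\label{Lsc}
Let $g_i(t),$ $t\in[-T,0],$ be obtained from the flow of one four dimensional shrinking soliton $M$ by time shifts and parabolic rescalings. Suppose that $(M,g_i(t),x_i)$ converges smoothly on $[-T,0],$ in the pointed sense, to a flow $(X,h(t),x)$ obtained in the same way from a smooth shrinking soliton $X.$ Then
\begin{equation*}
\NN^{h}_{(x,0)}(T)\leq\liminf_{i\to\infty}\NN^{g_i}_{(x_i,0)}(T).
\end{equation*}
In particular, if the limit is static $\RR^4,$ then $\NN^{g_i}_{(x_i,0)}(T)\to0.$
\end{lemma}

\begin{proof}
Let $K_i$ and $K_\infty$ be the conjugate heat kernels based at $(x_i,0)$ and $(x,0),$ evaluated at time $-T.$ We pull $K_i$ back to the domains in $X$ on which the convergence takes place. On a fixed smooth bounded domain, $K_i$ dominates the Dirichlet kernel of $g_i,$ and the latter converges to the Dirichlet kernel of $h.$ Hence $\liminf K_i\geq K_\infty$ pointwise. All these kernels have total mass one, so $K_i\to K_\infty$ in $L^1_{loc}.$ Every subsequence therefore has a further subsequence converging almost everywhere.

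Let $\mu$ be the entropy of $M$ and $A=e^{-\mu}(4\pi T)^{-2}.$ Then
\begin{equation*}
\NN^{g_i}_{(x_i,0)}(T)=\int_MK_i\ln\frac A{K_i}\,dv_{g_i(-T)}+\mu-2,
\end{equation*}
and the same formula, with the same $A$ and $\mu,$ holds for $K_\infty.$ The integrands are nonnegative by Theorem \ref{LW}(a), so the conclusion follows from Fatou's lemma.
\end{proof}

\section{Entropy at small scales}

In this section, we prove Theorems \ref{Entropy} and \ref{Sheet}. We begin with blow-ups along the hypersurface $\{F=1\}.$ The next lemma is a variant of \cite[Theorem 1.7]{BB}. The base points are now centers of conjugate heat kernels, and no bound on the scalar curvature is needed.

\begin{lemma}
\label{Split}
Let $(M,g,f)$ be a four dimensional shrinking gradient Ricci soliton. Suppose that $F(x_m,t_m)=1$ and $s_m\leq t_m<0,$ with $s_m\to0$ and $t_m/s_m\to0.$ Suppose also that
\begin{equation*}
\NN_{(x_m,t_m)}(\tau|s_m|)\to W\quad\text{for every }\tau>0.
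\end{equation*}
Let $z_m$ be a center of $(x_m,t_m)$ at time $s_m,$ and put
\begin{equation*}
\hat g_m(t)=|s_m|^{-1}g(|s_m|t),\qquad u_m=|s_m|^{-\frac12}\left(F(\cdot,s_m)-1\right).
\end{equation*}
Then, along a subsequence, $(M,\hat g_m(t),z_m)$ converges smoothly on $(-\infty,0),$ in the pointed sense, to the flow of $N\times\RR,$ where $N$ is a smooth three dimensional shrinking gradient Ricci soliton. The functions $u_m$ converge to the coordinate of the factor $\RR.$
\end{lemma}

\begin{proof}
Apply Theorem \ref{Compact} with $\lambda_m=|s_m|.$ The flows $\hat g_m$ differ from those in the theorem by the time shift $t_m/s_m\to0.$ So they converge smoothly on the regular part of a soliton orbifold $(X,h,f_X).$

Fix a small ball in $X_{\mathrm{reg}}.$ The $\nu_{x_m,t_m;s_m}$-measure of its image in $M$ is bounded away from zero, as the limit kernel is positive. By the definition of a center, this image stays within bounded $\hat g_m(-1)$-distance of $z_m.$ Since $X_{\mathrm{reg}}$ is connected, the same is true for any compact subset of $X_{\mathrm{reg}}.$ By (\ref{radial}) and the Lipschitz bound for $\sqrt F,$ the functions $u_m$ are uniformly bounded on such a subset. In particular, $F(\cdot,s_m)\to1$ there.

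With respect to $\hat g_m(-1),$ the identities (\ref{F}) read
\begin{equation*}
|\nabla u_m|^2=F-|s_m|\,S,\qquad\Hess(u_m)=|s_m|^{\frac12}\left(\frac12\,\hat g_m(-1)-\Ric\right).
\end{equation*}
The curvatures in these formulas converge smoothly on $X_{\mathrm{reg}}.$ So a subsequence of $u_m$ converges smoothly to a function $u$ on $X_{\mathrm{reg}}$ with
\begin{equation*}
|\nabla u|=1,\qquad\Hess(u)=0.
\end{equation*}

Suppose that $X$ has a singular point. It is modeled on $\RR^4/\Gamma,$ where $\Gamma$ is nontrivial and acts freely on $\Sp^3.$ The lift of $\nabla u$ to a punctured orbifold chart is parallel, so it extends across the origin. Its value there is a unit vector fixed by $\Gamma,$ which is impossible.

Thus $X$ is a complete smooth manifold. As $z_m$ stays at bounded distance from the image of a fixed ball, we may use it as the base point of the convergence. The flow of $\nabla u$ splits $X$ isometrically as $N\times\RR$ with $N=\{u=0\}.$ Restricting the soliton equation to the totally geodesic hypersurface $N$ shows that $N$ is a shrinking soliton.
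\end{proof}

The following proposition is the main step. When $N$ is a three dimensional shrinking soliton, the flow of $N\times\RR$ is invariant under translations of the factor $\RR.$ So its entropy at the point $((y,a),-1)$ does not depend on $a,$ and we denote it by $\NN^N_y(\tau).$

\begin{proposition}
\label{Two}
Let $(M,g,f)$ be an orientable four dimensional shrinking gradient Ricci soliton. Suppose that there are $\theta<0,$ points $\bar x_j\in M$ and numbers $\tau_j\to0$ such that $\NN_{\bar x_j}(\tau_j)\leq\theta.$ Then for any $T\geq1$ and $L\geq1$ there are an orientable three dimensional shrinking gradient Ricci soliton $N$ and points $y,z\in N$ with
\begin{equation}
d_N(y,z)\geq L,\qquad\NN^N_y(T)\leq\theta+\eta(T),\qquad\NN^N_z(T)\leq\theta+\eta(T). \label{two}
\end{equation}
Moreover, $N\times\RR$ is a smooth pointed limit of $(M,g)$ along a sequence going to infinity.
\end{proposition}

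\begin{proof}
We may assume $0<\tau_j\leq1.$ If a subsequence of $\bar x_j$ stayed in a compact set, then the flows rescaled by $\tau_j^{-1}$ at $(\bar x_j,-1)$ would converge to static $\RR^4.$ By Lemma \ref{Lsc}, this contradicts $\theta<0.$ Hence $f(\bar x_j)\to\infty.$ Define
\begin{equation*}
t_j=-\frac1{f(\bar x_j)},\qquad x_j=\phi_{t_j}^{-1}(\bar x_j).
\end{equation*}
Then $t_j\to0$ and $F(x_j,t_j)=1.$ By (\ref{scale}) and monotonicity,
\begin{equation}
\NN_{(x_j,t_j)}(\tau)\leq\theta\quad\text{for all }\tau\geq\tau_j|t_j|. \label{low}
\end{equation}

\textbf{Step 1.} We select pairs of points from this sequence. Let $n_j(s)=\NN_{(x_j,t_j)}(t_j-s)$ for $s<t_j,$ and $n_j(s)=0$ for $t_j\leq s<0.$ These functions are nondecreasing with values in $[\mu,0].$ By Helly's theorem, we may assume that they converge pointwise on $(-\infty,0)$ to a nondecreasing function $n_\infty.$ Put $W=\lim_{s\to0}n_\infty(s).$

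For each integer $m\geq1$ and all large $j,$ let $p_{j,m}$ be a center of $(x_j,t_j)$ at time $-\frac1m.$ For fixed $m,$ these points lie in a compact set by (\ref{radial}) and (\ref{growth}). After passing to a diagonal subsequence, $p_{j,m}$ converges as $j\to\infty$ for every $m.$

Given $m,$ first choose $j=j(m)\geq m$ so large that $t_j>-\frac1m$ and
\begin{equation}
d_{-1/m}(p_{j,m},p_{k,m})\leq m^{-\frac12}\quad\text{for all large }k. \label{close}
\end{equation}
Then choose $k=k(m)>j$ so large that (\ref{close}) holds, that $|t_k|<|t_j|/m,$ and that $|n_k-n_\infty|\leq\frac1m$ at the two times $-m^{-1/2}$ and $t_j/m.$ By monotonicity,
\begin{equation}
\sup_{[-m^{-1/2},\,t_j/m]}|n_k-W|\leq W-n_\infty(-m^{-1/2})+\frac1m, \label{const}
\end{equation}
and the right side tends to zero as $m\to\infty.$ From now on, $j$ and $k$ stand for $j(m)$ and $k(m).$

\textbf{Step 2.} We select the scale of the blow-up. For $-\frac1m\leq s\leq t_j$ define
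\begin{equation*}
V_m(s)=|s|^{-\frac12}\int_M\int_Md_s(q,q')\,d\nu_{x_j,t_j;s}(q)\,d\nu_{x_k,t_k;s}(q').
\end{equation*}
This function is continuous. Indeed, the two measures depend weakly continuously on $s,$ and $d_s(q,q')$ is jointly continuous in $(s,q,q').$ Furthermore, (\ref{growth}) gives
\begin{equation*}
d_s(q,q')\leq2\sqrt{F(q,s)}+2\sqrt{F(q',s)}+2c\sqrt{|s|},
\end{equation*}
so the second moment of $d_s$ is bounded by Lemma \ref{Center}(ii). This provides the required uniform integrability.

If $q$ and $q'$ are centers of $(x_j,t_j)$ and $(x_k,t_k)$ at time $s,$ then
\begin{equation}
\left|V_m(s)-|s|^{-\frac12}d_s(q,q')\right|\leq2\sqrt H. \label{V}
\end{equation}
Put $L'=L+4\sqrt H.$ By (\ref{close}), we have $V_m(-\frac1m)\leq1+2\sqrt H<L'.$ Let $s_m$ be the first time in $[-\frac1m,t_j]$ at which $V_m=L',$ and let $s_m=t_j$ if there is no such time. Thus
\begin{equation}
V_m(s_m)\leq L',\quad\text{with equality if }s_m<t_j. \label{stop}
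\end{equation}

Note that $s_m\to0$ and $0<t_k/s_m\leq\frac1m.$ For fixed $\tau>0$ and large $m,$
\begin{equation*}
-m^{-\frac12}\leq-\frac{1+\tau}m\leq t_k-\tau|s_m|\leq\tau\,t_j\leq\frac{t_j}m.
\end{equation*}
So (\ref{const}) implies that $\NN_{(x_k,t_k)}(\tau|s_m|)\to W$ for every $\tau>0.$

\textbf{Step 3.} We pass to the limit. Let $y_m$ and $z_m$ be centers of $(x_j,t_j)$ and $(x_k,t_k)$ at time $s_m.$ By Step 2, Lemma \ref{Split} applies to the points $(x_k,t_k).$ Along a subsequence, $(M,\hat g_m(t),z_m)$ converges smoothly to the flow of $N\times\RR.$ The limit is orientable, since each of its bounded domains embeds in $M.$ The map $\phi_{s_m}$ is an isometry from $\hat g_m(-1)$ to $g,$ and
\begin{equation*}
f(\phi_{s_m}(z_m))=|s_m|^{-1}F(z_m,s_m)\to\infty
\end{equation*}
by (\ref{radial}). This proves the last assertion of the proposition.

By (\ref{V}) and (\ref{stop}), the $\hat g_m(-1)$-distance from $y_m$ to $z_m$ is at most $L'+2\sqrt H.$ So we may assume that $y_m\to(y,a)$ and $z_m\to(z,b)$ in $N\times\RR.$ Both $(x_j,t_j)$ and $(x_k,t_k)$ lie on $\{F=1\},$ so (\ref{radial}) applies to both centers. As $a=\lim u_m(y_m)$ and $b=\lim u_m(z_m),$ it gives
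\begin{equation}
|a|\leq\sqrt H,\qquad|b|\leq\sqrt H. \label{ab}
\end{equation}

We claim that $s_m<t_j$ for all large $m.$ Otherwise, along a subsequence, $s_m=t_j$ and $y_m=x_j.$ The flows $\hat g_m$ converge smoothly near $(y_m,-1).$ After a further rescaling by $\tau_j^{-1}\to\infty$ at this point, they converge to static $\RR^4.$ Lemma \ref{Lsc} then gives $\NN_{(x_j,t_j)}(\tau_j|t_j|)\to0,$ contrary to (\ref{low}). This proves the claim.

Consequently, $V_m(s_m)=L'.$ By (\ref{V}), the distance from $(y,a)$ to $(z,b)$ is at least $L'-2\sqrt H.$ In view of (\ref{ab}),
\begin{equation*}
d_N(y,z)\geq L'-4\sqrt H=L.
\end{equation*}
Finally, $T|s_m|\geq|t_j|\geq|t_k|.$ So Lemma \ref{Center}(iii) and (\ref{low}) imply
\begin{equation*}
\NN_{(y_m,s_m)}(T|s_m|)\leq\theta+\eta(T),\qquad\NN_{(z_m,s_m)}(T|s_m|)\leq\theta+\eta(T).
\end{equation*}
These bounds pass to the limit by Lemma \ref{Lsc}, and (\ref{two}) is proved.
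\end{proof}

By \cite{P, N, NW, CCZ}, an orientable three dimensional shrinking gradient Ricci soliton is one of
\begin{equation}
\RR^3,\qquad\Sp^3/\Gamma,\qquad\Sp^2\times\RR,\qquad Z=(\Sp^2\times\RR)/\mathbb{Z}_2, \label{list}
\end{equation}
where $\mathbb{Z}_2$ acts by $(\omega,a)\mapsto(-\omega,-a).$ Here $\Sp^3$ has radius $2,$ so $\Sp^3/\Gamma$ has diameter at most $2\pi.$ The orientability assumption serves only to remove $\mathbb{RP}^2\times\RR$ from this list.

\begin{proof}[Proof of Theorem \ref{Entropy}]
The limit exists by monotonicity. If it is less than $\ln\frac2e,$ then the hypothesis of Proposition \ref{Two} holds for some $\theta<\ln\frac2e.$ Fix $T\geq1$ so large that $\theta':=\theta+\eta(T)<\ln\frac2e.$ For $N$ in the list (\ref{list}), consider the set
\begin{equation*}
E(N)=\left\{y\in N:\ \NN^N_y(T)\leq\theta'\right\}.
\end{equation*}
If $N=\RR^3$ or $N=\Sp^2\times\RR,$ then $N\times\RR$ has entropy at least $\ln\frac2e,$ and $E(N)$ is empty by Theorem \ref{LW}(c). If $N=\Sp^3/\Gamma,$ then $E(N)$ has diameter at most $2\pi.$

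Let $N=Z.$ If $y_i\to\infty$ in $Z,$ then the flow of $Z\times\RR$ based at $(y_i,0)$ converges smoothly to the flow of $\Sp^2\times\RR^2.$ By Lemma \ref{Lsc} and Theorem \ref{LW}(c),
\begin{equation*}
\liminf_{i\to\infty}\NN^Z_{y_i}(T)\geq\ln\frac2e>\theta'.
\end{equation*}
So $E(Z)$ is bounded.

Hence there is a number $L_0,$ depending only on $T$ and $\theta',$ such that $E(N)$ has diameter at most $L_0$ for every $N$ in (\ref{list}). This contradicts Proposition \ref{Two} with $L=L_0+1.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sheet}]
Since the curvature is unbounded, Theorem \ref{LW}(e) provides points $\bar x_j$ and numbers $\tau_j\to0$ with $\NN_{\bar x_j}(\tau_j)<-\varepsilon_0.$ Apply Proposition \ref{Two} with $\theta=-\varepsilon_0,$ with $L>2\pi,$ and with $T$ so large that $\eta(T)<\varepsilon_0.$ The resulting soliton $N$ is not $\Sp^3/\Gamma$ because of its diameter. It is not $\RR^3$ because $\NN^N_y(T)<0.$ So either $\Sp^2\times\RR^2$ or $Z\times\RR$ is a limit of $(M,g)$ at infinity. The former is a pointed limit of the latter, and a diagonal argument completes the proof.
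\end{proof}

\section{Curvature estimates}

In this section, we bound the curvature in terms of $1+S.$ The point is that small scalar curvature at a single point forces a self-similar blow-up at that point to be a flat cone, while Theorem \ref{Entropy} leaves no room for a nontrivial one.

\begin{proposition}
\label{Rough}
Let $(M,g,f)$ be a four dimensional shrinking gradient Ricci soliton. Then for each $k\geq0$ there is a constant $C_k$ such that
\begin{equation}
|\nabla^k\Rm|\leq C_k\,(1+S)^{1+\frac k2}\quad\text{on }M. \label{rough}
\end{equation}
\end{proposition}

\begin{proof}
By passing to the orientation cover, we may assume that $M$ is orientable. We show that there is $\delta>0$ with
\begin{equation}
\NN_x\left(\frac\delta{1+S(x)}\right)\geq-\varepsilon_0\quad\text{for all }x\in M. \label{reg}
\end{equation}
Then (\ref{rough}) follows from Theorem \ref{LW}(e) and Shi's local derivative estimates \cite{Shi}.

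If (\ref{reg}) fails for every $\delta,$ there are $x_i\in M$ and $a_i>0$ such that
\begin{equation*}
\NN_{x_i}(a_i)<-\varepsilon_0,\qquad a_i\,(1+S(x_i))\to0.
\end{equation*}
We find a self-similar scale by the usual pigeonhole argument, as in \cite{CN, B3}. Choose integers $m_i\to\infty$ with $m_i^{2m_i+1}a_i\,(1+S(x_i))\leq1.$ The function $\NN_{x_i}$ is monotone with values in $[\mu,0].$ So its oscillation is at most $|\mu|/m_i$ on one of the intervals
\begin{equation*}
\left[m_i^{2l}a_i,\ m_i^{2l+2}a_i\right],\qquad l=0,\dots,m_i-1.
\end{equation*}
Let $\lambda_i=m_i^{2l+1}a_i$ for such an $l.$ Then
\begin{equation}
\lambda_i\geq a_i,\qquad\lambda_i\,(1+S(x_i))\leq\frac1{m_i}. \label{lam}
\end{equation}
Along a subsequence, $\NN_{x_i}(\lambda_i\tau)$ converges for every $\tau>0$ to a number $W$ independent of $\tau.$ Since $\lambda_i\geq a_i$ and $\lambda_i\to0,$ monotonicity and Theorem \ref{Entropy} give
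\begin{equation}
-\ln2<\ln\frac2e\leq W\leq-\varepsilon_0. \label{gap}
\end{equation}

Let $(X,h,f_X)$ be the orbifold given by Theorem \ref{Compact} for the points $(x_i,-1)$ and the scales $\lambda_i.$ Along the Ricci flow, $S\geq0$ and $\square S=2|\Ric|^2\geq0.$ By Lemma \ref{Center}(i) and (\ref{lam}),
\begin{equation*}
\int_M\lambda_i\,S(\cdot,-1-\lambda_i)\,d\nu_{x_i,-1;-1-\lambda_i}\leq\lambda_i\,S(x_i)\to0.
\end{equation*}
The integrand is the scalar curvature of $g_i(-1).$ As the kernels converge on $X_{\mathrm{reg}}$ to a positive function, the scalar curvature of $X$ vanishes identically.

The soliton identity $\Delta_fS=S-2|\Ric|^2$ now shows that $X$ is Ricci flat, so $\Hess(f_X)=\frac12h.$ The flow of $-\nabla f_X$ consists of homotheties and contracts $X$ to a point. Hence $X$ is isometric to its tangent cone $\RR^4/\Gamma$ at that point, and $f_X=\frac14|x|^2$ under the normalization (\ref{norm}). Its entropy is $W=-\ln|\Gamma|.$ No positive integer $|\Gamma|$ is compatible with (\ref{gap}). This contradiction proves (\ref{reg}).
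\end{proof}

\section{Improved curvature estimates}

In this section, we complete the proof of Theorem \ref{Main}. We may assume that $M$ is not flat, so $S>0.$ It remains to improve (\ref{rough}) where $S$ is small, and we work on the open set
\begin{equation*}
\Omega=\left\{x\in M:\ S(x)<1\ \text{ and }\ f(x)>3\right\}.
\end{equation*}
On $\Omega,$ we have $|\nabla f|^2>2$ by (\ref{norm}), and each $\nabla^k\Rm$ is bounded by Proposition \ref{Rough}. Since $\{f\leq3\}$ is compact, there is $c_0>0$ with
\begin{equation}
S\geq c_0\quad\text{on }M\setminus\Omega. \label{off}
\end{equation}

We use the standard soliton identities
\begin{align}
\Delta_fS&=S-2|\Ric|^2,\label{id}\\
\Delta_fR_{ij}&=R_{ij}-2R_{ikjl}R_{kl},\notag\\
R_{ijkl}f_l&=\nabla_jR_{ik}-\nabla_iR_{jk},\notag\\
\Delta_f\nabla^k\Rm&=\left(1+\frac k2\right)\nabla^k\Rm+\sum_{l=0}^k\nabla^l\Rm\ast\nabla^{k-l}\Rm.\notag
\end{align}
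The last one is the evolution equation of $\nabla^k\Rm$ under the Ricci flow, written for a self-similar solution.

The following comparison lemma adapts to shrinking solitons a device used for steady solitons by Chan \cite{Cha}; see also \cite{CC, CMZ}. We say that a differential inequality for $v$ holds in the barrier sense if, at each point, it is satisfied by a smooth function touching $v$ from below at that point.

\begin{lemma}
\label{Compare}
Let $v$ be bounded and continuous on $\overline\Omega.$ Suppose that for some constant $A\geq0,$
\begin{equation}
\Delta_fv\geq v-A\,|\Ric|^2\quad\text{on }\Omega \label{sub}
\end{equation}
in the barrier sense. Then $v\leq\Lambda\,S$ on $\Omega$ for some constant $\Lambda.$
\end{lemma}

\begin{proof}
By (\ref{off}), we can choose $\Lambda\geq\frac A2$ so that $w=v-\Lambda S$ is nonpositive on $\partial\Omega.$ By (\ref{id}) and (\ref{sub}),
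\begin{equation*}
\Delta_fw\geq w+(2\Lambda-A)\,|\Ric|^2\geq w.
\end{equation*}
Let $\varepsilon>0$ and suppose that $w-\varepsilon f$ is positive somewhere in $\Omega.$ As $w$ is bounded and $f$ is proper, this function attains a positive maximum at a point of $\Omega.$ At that point,
\begin{equation*}
0\geq\Delta_f(w-\varepsilon f)\geq w+\varepsilon\,(f-2)>0,
\end{equation*}
which is absurd. Hence $w\leq\varepsilon f$ on $\Omega,$ and we let $\varepsilon\to0.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
On $M\setminus\Omega,$ the theorem follows from (\ref{rough}) and (\ref{off}). So it suffices to prove that for each $k\geq0,$
\begin{equation}
|\nabla^k\Rm|\leq C\,S\quad\text{on }\Omega. \label{goal}
\end{equation}
Below, $c$ and $c_1$ are universal constants, while $C$ may depend on $k$ and on the soliton.

If a tensor $P$ satisfies $\Delta_fP=aP+Q$ for a constant $a\geq1,$ then
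\begin{equation}
\Delta_f|P|\geq|P|-|Q| \label{kato}
\end{equation}
in the barrier sense. This is Kato's inequality where $P\neq0.$ At a zero of $P,$ the constant function $0$ is a barrier.

We start with $k=0$ and recall the key observation of \cite{MW1}. At a point of $\Omega,$ take an orthonormal frame with $e_4=\nabla f/|\nabla f|.$ By (\ref{id}),
\begin{equation*}
|R_{ijk4}|\leq\frac{2\,|\nabla\Ric|}{|\nabla f|}.
\end{equation*}
The remaining components $R_{abcd},$ with indices at most $3,$ form an algebraic curvature tensor in dimension three. It is determined linearly by its contraction $R_{ac}-R_{a4c4}.$ Since $|\nabla f|^2>2,$ we get
\begin{equation*}
|\Rm|^2\leq c\left(|\Ric|^2+|\nabla\Ric|^2\right)\quad\text{on }\Omega.
\end{equation*}
Combining this with (\ref{id}) and (\ref{kato}), we obtain
\begin{equation*}
\Delta_f|\Rm|\geq|\Rm|-c_1\left(|\Ric|^2+|\nabla\Ric|^2\right).
\end{equation*}
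On the other hand, $\Rm$ is bounded on $\Omega,$ so
\begin{equation*}
\Delta_f|\Ric|^2\geq2|\nabla\Ric|^2+2|\Ric|^2-C\,|\Ric|^2.
\end{equation*}
Therefore, the bounded function $v=|\Rm|+c_1|\Ric|^2$ satisfies (\ref{sub}). Lemma \ref{Compare} gives (\ref{goal}) for $k=0.$

Now let $k\geq1$ and assume (\ref{goal}) for all orders less than $k.$ By (\ref{id}) and (\ref{kato}), on $\Omega$ we have
\begin{align*}
\Delta_f|\nabla^k\Rm|&\geq|\nabla^k\Rm|-C\,S\,|\nabla^k\Rm|-C\,S^2\\
&\geq|\nabla^k\Rm|-|\nabla^k\Rm|^2-C\,S^2
\end{align*}
and
\begin{equation*}
\Delta_f|\nabla^{k-1}\Rm|^2\geq2|\nabla^k\Rm|^2+2|\nabla^{k-1}\Rm|^2-C\,S^3.
\end{equation*}
Note that $S^3\leq S^2\leq4|\Ric|^2$ on $\Omega.$ Adding the two inequalities shows that
\begin{equation*}
v=|\nabla^k\Rm|+|\nabla^{k-1}\Rm|^2
\end{equation*}
satisfies (\ref{sub}). It is bounded on $\overline\Omega$ by Proposition \ref{Rough}. Lemma \ref{Compare} yields (\ref{goal}) for $k,$ and the theorem follows by induction.
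\end{proof}

\end{document}
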